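# Quantum Peierls argument, gapped phases and symmetry breaking at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in two or more dimensions, the spontaneous breaking of a discrete symmetry survives at low positive temperature throughout the interior of the gapped quantum phase that contains the classical ferromagnet. This follows from a Peierls argument for quantum spin systems whose input is a single operator inequality. It requires neither a small quantum term, nor reflection positivity, nor a sign condition on matrix elements. In particular, every saturated ferromagnet orders at low temperature once an arbitrarily weak easy-axis anisotropy is added.

**Contents**

1. Introduction
   - 1.1 Quantum spin models
   - 1.2 Classical Peierls argument
   - 1.3 Quantum Peierls argument
   - 1.4 Definitions and results
2. Quantum spin models with a Peierls condition
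3. Quantum Peierls argument
   - 3.1 The contour model
   - 3.2 Bound on the contour weights
   - 3.3 Long-range order

## 1. Introduction

A basic open problem in quantum statistical mechanics is to deduce order at positive temperature from order in the ground state. In the standard picture of quantum phase transitions [Sa11], a gapped phase that breaks a discrete symmetry in dimension $d\ge2$ has a positive critical temperature, which can only vanish at the boundary of the phase. The reason given is the one found by Peierls [Pe36]: a domain wall costs an energy proportional to its area. For classical systems this is a theorem of great generality [PS75]. For quantum systems the argument is incomplete, because locating a domain wall disturbs the state, and the disturbance may cost more energy than the wall.

Rigorous results are available in three situations.

- Small quantum perturbations of classical models were treated by Ginibre [Gi69] and Robinson [Ro69], and in general by Borgs, Kotecký and Ueltschi [BKU96] and Datta, Fernández and Fröhlich [DFF96].
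- Reflection positive models were treated by Fröhlich and Lieb [FL78]. This property already fails for the Heisenberg ferromagnet [Sp85].
- Some models have a graphical representation with positive weights. This is how Kennedy [Ke85] proved long-range order in the XXZ ferromagnet for any easy-axis anisotropy, and how the Ising model in a transverse field is analyzed [BG09].

More is known at zero temperature. Ground states in the same gapped phase are related by quasi-local unitaries [HW05, BMNS12]. The gap is stable for large classes of frustration-free models [Ya06, BHM10], including models with a broken symmetry [NSY22]. Yin and Lucas [YL25] used a quantum Peierls condition, formulated as an energy barrier, to show that symmetry-breaking eigenstates withstand weak perturbations even without a gap. We know of no earlier theorem that gives thermal order across a whole gapped phase.

In this paper we prove such a theorem. It applies to every Hamiltonian that is connected to the classical Ising or Potts ferromagnet by a symmetric gapped path, and whose gap is not closed by arbitrarily small symmetric perturbations. The last assumption cannot be dropped (see section 2), and neither can $d\ge2$ [Ar75].

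The proof goes through a *Peierls condition*: after a quasi-local change of basis, the Hamiltonian dominates a positive multiple of the number of defects. The multiple may be arbitrarily small compared with the off-diagonal terms. We show that this condition holds in the interior of the phase, and that it implies long-range order.

### 1.1. Quantum spin models

Let $\Lambda=(\mathbb Z/N\mathbb Z)^d$, with the $\ell^\infty$ distance $|x-y|$ and balls $\Lambda_r(x)$. Each site carries a copy of $\mathbb C^q$ with a fixed basis. A *configuration* $\eta\in\{1,\dots,q\}^\Lambda$ labels a product basis vector $|\eta\rangle$, and we identify functions of $\eta$ with diagonal operators.

A *Hamiltonian* is a sum $H=\sum_xh_x$ of self-adjoint operators, with $h_x$ supported in $\Lambda_{r_0}(x)$ and $\|h_x\|\le J$. A *macroscopic observable* is an average $O=|\Lambda|^{-1}\sum_xO_x$ of self-adjoint operators, with $O_x$ supported in $\Lambda_{r_0}(x)$ and $\|O_x\|\le1$. The range $r_0\ge1$ is fixed but arbitrary.

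For a density matrix $\sigma$ we write $\sigma(A)=\operatorname{Tr}\sigma A$, and denote its entropy by $S(\sigma)$ and its marginal on $X\subset\Lambda$ by $\sigma_X$. The free energy $\mathcal F(\sigma)=\sigma(H)-\beta^{-1}S(\sigma)$ is minimized by the Gibbs state $\rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$:
$$\mathcal F(\sigma)-\mathcal F(\rho)=\beta^{-1}\sigma(\log\sigma-\log\rho)\ge0.\tag{1.1}$$

We measure the dependence of an operator on a site $y$ by
$$\operatorname{osc}_y(A):=\sup\{\|[A,w]\|:\ w\text{ is a unitary supported at }y\}.$$
Let $\mathbb E_XA$ be the normalized partial trace of $A$ over $\Lambda\setminus X$. It is obtained by averaging over conjugations by unitaries at each site outside $X$. Hence it is positive, unital, does not increase $\operatorname{osc}_y$, and satisfies
$$\|A-\mathbb E_XA\|\le\sum_{y\notin X}\operatorname{osc}_y(A).\tag{1.2}$$
An operator $A'$ supported in $X$ commutes with $\mathbb E_{\Lambda\setminus X}A$, so
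$$\|[A,A']\|\le2\|A'\|\sum_{y\in X}\operatorname{osc}_y(A).\tag{1.3}$$

### 1.2. Classical Peierls argument

We recall the classical argument in the form that we will generalize. Suppose that a contour of size $n$ occurs in the Ising model with probability $\zeta$. Conditioning on this event raises the free energy by $\beta^{-1}\log(1/\zeta)$. Flipping the spins inside the contour then lowers the energy by a multiple of $n$ and leaves the entropy unchanged. By (1.1), the net change cannot be negative, so $\zeta\le e^{-c\beta n}$.

### 1.3. Quantum Peierls argument

In a quantum system both steps have an additional cost. Conditioning on a contour does not commute with $H$, and cutting the contour out destroys coherences. Each costs an energy of order $n$ times the size of the off-diagonal terms, which can exceed the gain.

We separate these costs from the gain by working with blocks of a large side $L$. A block belongs to a phase if it agrees with that phase up to a small fraction $\delta$ of its sites. We condition softly, using a Lipschitz function of the block averages. For each block of a contour, the balance is as follows.

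| Contribution to the free energy | Size |
|---|---|
| Energy recovered by removing the contour | at least $c\,\delta^{1-1/d}L^{d-1}$ |
| Energy spent on cutting around it | at most $C\delta L^{d-1}$ |
| Energy spent on conditioning | bounded uniformly in $L$ |
| Entropy terms | at most $CL^d/\beta$ |

The first line dominates if we take $\delta$ small, then $L$ large, then $\beta$ large. No expansion is needed.

Contours built from block averages are familiar from Kac models [LMP99]. Choosing a cut by averaging over its position is the minimal section argument of phase separation theory [BIV00]. The soft conditioning is a relative of the IMS localization formula [Si83].

### 1.4. Definitions and results

Let $g_1,\dots,g_\tau$, with $\tau\ge2$, be distinct configurations of period $p$ in every direction, where $p$ divides $N$. We write $\langle A\rangle_i=\langle g_i|A|g_i\rangle$. Let $P_x^i$ be the indicator that $\eta$ agrees with $g_i$ on $Q_x:=x+\{0,\dots,p\}^d$. If $i\ne j$, then $P^i_xP^j_y=0$ whenever $x$ and $y$ are equal or nearest neighbors. The number of *defects* is
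$$D:=\sum_{x\in\Lambda}D_x,\qquad D_x:=1-\sum_{i=1}^\tau P_x^i.$$
We write $D_X=\sum_{x\in X}D_x$. For $p=1$, $D$ is a classical ferromagnet of Potts type.

**Definition 1.1** (Peierls condition). A Hamiltonian $H$ satisfies the *Peierls condition* with constant $\kappa>0$ if there is a unitary $U$ with the following properties.

- *Quasi-locality.* For operators $A$ and $A'$ supported at single sites $x$ and $y$,
$$\|[UAU^*,A']\|\le J\|A\|\|A'\|(1+|x-y|)^{-3d-2}.\tag{1.4}$$
- *Symmetry.* For every $i$ there is an operator $T_i$ that commutes with $H$ and $U$ and maps $|g_i\rangle$ to a multiple of $|g_1\rangle$. It is the product of a translation by a vector $\xi_i$, with $|\xi_i|\le p$, and a tensor power of a one-site unitary or antiunitary.
- *Cost of defects.*
$$U^*HU\ge\langle U^*HU\rangle_1-J+\kappa D.\tag{1.5}$$

We set $\Omega_i:=U|g_i\rangle$.

**Remark:** The case $U=1$ already includes strongly quantum models, since $\kappa/J$ may be as small as we like. The constant $-J$ in (1.5) accommodates the finite-volume splitting of the ground states.

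**Theorem 1.2** (long-range order at positive temperature). *Fix $d\ge2$, the parameters $q,p,\tau,r_0,J,\kappa$, and $\epsilon>0$. There exist $\beta_0,N_0<\infty$ and $v_0>0$ such that the following holds for $\beta\ge\beta_0$ and $N\ge N_0$.*

*Let $H$ satisfy the Peierls condition. Let $V=\sum_xv_x$ be a Hamiltonian with $\|v_x\|\le v_0$ and $T_iv_xT_i^{-1}=v_{x+\xi_i}$, and let $\rho$ be the Gibbs state of $H+V$. Then, for every macroscopic observable $O$ and every 1-Lipschitz function $f$,*
$$\Big|\rho(f(O))-\frac1\tau\sum_{i=1}^\tau f\big(\langle\Omega_i|O|\Omega_i\rangle\big)\Big|\le\epsilon.\tag{1.6}$$

Thus, uniformly in the volume, an order parameter is concentrated near its $\tau$ zero-temperature values, each of which has weight close to $1/\tau$.

We now turn to gapped phases. Take $p=1$ and $g_i\equiv i$. Let a finite group $G$ act on each site by a unitary representation that permutes the basis vectors $|1\rangle,\dots,|\tau\rangle$ transitively, up to phases. We denote the eigenvalues of $H$, with multiplicity, by $E_1(H)\le E_2(H)\le\cdots$.

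**Definition 1.3** (ferromagnetic phase). Let $(H_N)$ be a sequence of Hamiltonians on tori of sizes $N\to\infty$.

- It belongs to the *ferromagnetic phase* if there are $C^1$ paths of Hamiltonians $H_N(s)$, $s\in[0,1]$, that commute with $G$, go from $D$ to $H_N$, and satisfy
$$\inf_{N,s}\big(E_{\tau+1}(H_N(s))-E_\tau(H_N(s))\big)>0.$$
The range, and the norms of the terms and of their $s$-derivatives, are bounded uniformly in $N$ and $s$.
- It is an *interior point* of the phase if, in addition, the following holds. Let $\Phi_N=\sum_{x,r}\Phi_{N,x,r}$, where $\Phi_{N,x,r}$ is self-adjoint, commutes with $G$, is supported in $\Lambda_r(x)$, and has norm at most $e^{-\sqrt r}$. Then there is $s_0>0$ such that, for all large $N$ and all $s\in[0,s_0]$,
$$E_{\tau+1}(H_N+s\Phi_N)>E_\tau(H_N+s\Phi_N).$$

The first item is the usual definition of a gapped phase [CGW10, BMNS12].

**Theorem 1.4** (thermal stability of the ferromagnetic phase). *Let $d\ge2$, and let $(H_N)$ be an interior point of the ferromagnetic phase. For large $N$, $H_N$ satisfies the Peierls condition with constants independent of $N$, and $\Omega_1,\dots,\Omega_\tau$ span the space of its $\tau$ lowest eigenvectors. In particular, (1.6) holds.*

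*If, in addition, the $H_N$ come from one translation-invariant interaction on $\mathbb Z^d$, then for every sufficiently large $\beta$ this interaction has a KMS state that is not $G$-invariant.*

**Remark:** We do not prove that there are exactly $\tau$ pure states, and the value of $\beta_0$ given by the proof is far from optimal. Phases in which the symmetry-breaking states also have topological order are outside the scope of these theorems.

## 2. Quantum spin models with a Peierls condition

We verify the Peierls condition for three classes of models, and then give an example at the boundary of the phase.

**1 - Easy-axis ferromagnets.** Consider spins of any magnitude $\mathsf s$. Let $H_0$ be any Hamiltonian for which the state with all spins up is a ground state, and which commutes either with time reversal or with the spin rotation by $\pi$ about the first axis. For $\alpha>0$ set
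$$H=H_0+\alpha\sum_{\langle x,y\rangle}(\mathsf s^2-S_x^3S_y^3),$$
where the sum runs over nearest neighbors.

Take $U=1$, $p=1$, and let $g_1,g_2$ be the two polarized configurations. Each summand vanishes if both spins equal $\mathsf s$ or both equal $-\mathsf s$, and is at least $\frac12$ otherwise. Every defect cube contains an edge of the second kind, and an edge lies in $2^{d-1}$ cubes. So (1.5) holds with $\kappa=2^{-d}\alpha$. Theorem 1.2 gives long-range order for every $\alpha>0$, whether or not $H_0$ contains frustration, ring exchange, complex couplings or disorder.

For a frustrated example, take $d=2$ and $\mathsf s=\frac12$, let $X_{xy}$ exchange two spins, and set
$$H_0=\sum_{\langle x,y\rangle}(1-X_{xy})-j\sum_{\text{diagonals }\{x,z\}}(1-X_{xz}),\qquad0\le j\le\tfrac14.$$
On three spins, $1-X_{xz}\le2(1-X_{xy})+2(1-X_{yz})$. Indeed, both sides vanish for total spin $\frac32$, and $X_{xy}+X_{yz}+X_{xz}=0$ for total spin $\frac12$. Averaging over the two paths along each diagonal and summing gives $H_0\ge0$, so the polarized states are ground states.

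**2 - Quantum crystals.** Let $g_1,\dots,g_\tau$ be the translates of a non-constant periodic configuration. If $H_0$ is translation invariant and has $|g_1\rangle$ as a ground state, then $H_0+\kappa D$ satisfies the Peierls condition for every $\kappa>0$, with $U=1$ and translations $T_i$. In this case Theorem 1.2 gives crystalline order.

**3 - Interior points of the ferromagnetic phase.** We use the spectral flow of [HW05] and [BMNS12, sections 2 and 4], in the following form.

> For a path as in Definition 1.3, there is a unitary $U$ that maps the span of the $\tau$ lowest eigenvectors of $H_N(0)$ onto that of $H_N(1)$. It commutes with every unitary that commutes with the whole path. For one-site operators $A,A'$ at $x,y$, it satisfies $\|[UAU^*,A']\|\le C\|A\|\|A'\|e^{-|x-y|^{2/3}}$, with $C$ independent of $N$.

After enlarging $J$, this gives the first two items of Definition 1.1, with $T_i\in G$. It remains to prove (1.5).

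**3-1 -** By (1.3), $\operatorname{osc}_y(UD_xU^*)\le Ce^{-|x-y|^{2/3}}$. We decompose each $UD_xU^*$ into shells as in (3.2) below. The shells commute with $G$, so $-UDU^*$ is a fixed positive multiple of a perturbation allowed in Definition 1.3. Hence there is $\kappa>0$ such that
$$H^s:=H_N-sUDU^*$$
satisfies $E_{\tau+1}(H^s)>E_\tau(H^s)$ for $0\le s\le\kappa$ and large $N$.

The span of the $\Omega_i$ is invariant under $H^s$, and the eigenvalues of $H^s$ on it do not depend on $s$. The lowest eigenvalue on the orthogonal complement is continuous in $s$, and exceeds $E_\tau(H_N)$ at $s=0$. If it reached $E_\tau(H_N)$, we would have $E_{\tau+1}(H^s)=E_\tau(H^s)$. It therefore stays above, and
$$U^*H_NU\ge E_1(H_N)+\kappa D.$$

**3-2 -** The number $E_1(H_N)$ is the lowest eigenvalue of the matrix $\langle g_i|U^*H_NU|g_j\rangle$, whose diagonal entries are equal by symmetry. An operator contributes to an off-diagonal entry only if its support is the whole torus. By Lemma 3.1 below, these entries are at most
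$$CN^d\sum_{r\ge(N-1)/2}(1+r)^{-d-3}\le C.$$
Thus $E_1(H_N)\ge\langle U^*H_NU\rangle_1-C\tau$, which proves (1.5).

**4 - A boundary point.** Take $d=2$ and a set of Wang tiles that tiles the plane but no torus [Ro71]. A site is in state $+$, in state $-$, or carries a tile together with a free bit. An edge is allowed if it joins two $+$, two $-$, or two matching tiles. Let $H_N$ count the edges that are not allowed, and let $G$ exchange $+$ and $-$.

Both $H_N$ and $D$ vanish on the configurations $\eta\equiv\pm$ and are at least 1 on all others. Linear interpolation therefore places $(H_N)$ in the ferromagnetic phase.

However, as $N\to\infty$ and then $\beta\to\infty$, every limit of the Gibbs states maximizes the entropy among translation-invariant measures of zero energy. The tilings have entropy at least $\log2$, so such a limit gives no weight to $\pm$. Hence (1.6) fails for the density of $\pm$ sites, and Theorem 1.4 is false without the word "interior".

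## 3. Quantum Peierls argument

We first define random contours through a measurement of the blocks. We then bound their weights, and finally deduce long-range order.

Constants $c,C>0$ depend only on $d,q,p,\tau,r_0,J,\kappa$, and $C_\delta$ may also depend on $\delta$. We always assume that $L$ is an integer and
$$0<\delta\le\min(\tfrac1{10},\tfrac1\tau,3^{-d}),\qquad L\ge\max(\delta^{-2},20p,2r_0+1),\qquad N\ge8L,\qquad\|v_x\|\le\delta/L.$$

### 3.1. The contour model

**Lemma 3.1** (locality). *For every operator $A$,*
$$\operatorname{osc}_x(UAU^*)\le C\sum_y(1+|x-y|)^{-2d-2}\operatorname{osc}_y(A),\tag{3.1}$$
*and the same holds for $U^*AU$. If $A$ is self-adjoint and supported in $\Lambda_{r_0}(x)$, then $U^*AU=\sum_{r\ge0}A_r$, where $A_r$ is self-adjoint, supported in $\Lambda_r(x)$, and $\|A_r\|\le C\|A\|(1+r)^{-d-3}$. The same holds for $UAU^*$.*

*Proof:* Any operator $A'$ is the sum of its *shells* around $x$, namely $A'_0=\mathbb E_{\{x\}}A'$ and, for $r\ge1$,
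$$A'_r=(\mathbb E_{\Lambda_r(x)}-\mathbb E_{\Lambda_{r-1}(x)})A',\qquad\|A'_r\|\le\sum_{|y-x|=r}\operatorname{osc}_y(A').\tag{3.2}$$
The bound follows from (1.2).

Condition (1.4) is symmetric in $U$ and $U^*$. So, for a unitary $w$ at $x$, the shells of $U^*wU$ have norm at most $C(1+r)^{-2d-3}$. Since $\|[UAU^*,w]\|=\|[A,U^*wU]\|$, applying (1.3) to each shell gives (3.1). The second statement follows by inserting (3.1) in (3.2). $\square$

In particular,
$$\tilde H:=U^*(H+V)U=\sum_{x,r}h_{x,r},\qquad\|h_{x,r}\|\le C(1+r)^{-d-3},\tag{3.3}$$
with $h_{x,r}$ supported in $\Lambda_r(x)$. The operator $\tilde H$ commutes with every $T_i$, so $E:=\langle\tilde H\rangle_i$ does not depend on $i$.

Divide $\mathbb Z/N\mathbb Z$ into $M=\lfloor N/L\rfloor$ arcs of lengths between $L$ and $2L$. The products of these arcs are the *blocks*. They form a torus $(\mathbb Z/M\mathbb Z)^d$, in which two blocks are *adjacent* if their $\ell^\infty$ distance is 1. We identify a set of blocks with the union of its blocks.

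The deviation of a block $B$ from the phase $i$ is measured by
$$u_B^i:=\frac1{|B|}\sum_{x\in B}u_x^i,\qquad u_x^i:=1-P_x^i+\delta^{-1}D_x.$$
Since $u_B^i+u_B^j\ge1$ for $i\ne j$, at most one $i$ has $u_B^i<4\delta$. With $[s]:=\min(1,\max(0,s))$, define
$$\varphi_B^i:=[3-u_B^i/\delta],\qquad\varphi_B^0:=1-\sum_{i=1}^\tau\varphi_B^i,$$
$$\chi_B^i:=[u_B^i/\delta-3],\qquad\chi_B^0:=\sum_{i=1}^\tau[2-u_B^i/\delta].$$
These functions take values in $[0,1]$. For $a\in\{0,\dots,\tau\}$, the $\varphi_B^a$ form a partition of unity that assigns a label $a$ to the block. The function $\chi_B^a$ is a penalty for disagreeing with this label:
$$\varphi_B^a\chi_B^a=0,\qquad\chi_B^i<1\Rightarrow u_B^i<4\delta,\qquad\chi_B^0<1\Rightarrow\min_iu_B^i>\delta.\tag{3.4}$$

**Lemma 3.2** (block observables). *Let $f$ be one of the functions $\varphi_B^a,\chi_B^a$, and set $\hat f:=\mathbb E_B(UfU^*)$. Then $0\le\hat f\le1$ and*
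$$\|\hat f-UfU^*\|\le C_\delta/L,\qquad\sum_x\operatorname{osc}_x(\hat f)\le C_\delta.\tag{3.5}$$

*Proof:* Changing $\eta$ at one site $y$ changes $f$ by at most $C_\delta L^{-d}$, and does not change it if $\operatorname{dist}(y,B)>p$. The same bounds hold for $\operatorname{osc}_y(f)$, up to a factor 2. Summing (3.1) over $x$ gives the second inequality.

For a given vector $v$, at most $C(1+|v|)L^{d-1}$ sites $y$ satisfy $\operatorname{dist}(y,B)\le p$ and $y+v\notin B$. Summing (3.1) over $x\notin B$ and using (1.2) gives the first inequality. $\square$

The operators $\hat\varphi_B^a$ are positive and sum to 1 over $a$, and different blocks are disjoint. Therefore
$$\mathbb P(a):=\rho\Big(\prod_B\hat\varphi_B^{a(B)}\Big)$$
is a probability distribution on labelings $a$ of the blocks.

**Definition 3.3** (contours). Given a labeling $a$, a block is *correct* if it and all its adjacent blocks have the same non-zero label. A *cluster* is a connected component of the set of incorrect blocks. For a set $\Gamma$ of blocks, let $\bar\Gamma$ consist of $\Gamma$ and the blocks adjacent to it.

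A *contour* of $a$ is a pair $\gamma=(\Gamma,a|_{\bar\Gamma})$, in which $\Gamma$ is a non-empty union of clusters that admits a map $\ell$, from the blocks outside $\Gamma$ to $\{1,\dots,\tau\}$, such that

- $\ell$ takes equal values on adjacent blocks,
- $\ell=a$ on $\bar\Gamma\setminus\Gamma$.

The *size* $n$ of $\gamma$ is the number of blocks in $\Gamma$.

A cluster is *small* if its diameter in the torus of blocks is less than $M/4$, and *large* otherwise. A small cluster $\Gamma$ lies in a cube of blocks $\square_\Gamma$ of the same diameter, which we fix. The large clusters will be treated as a single contour, as is customary on a torus [BK90].

**Lemma 3.4** (contour mapping). *Every small cluster defines a contour, and so does the union of the large clusters if it is non-empty. If there is no large cluster, then all the blocks outside the cubes $\square_\Gamma$ have the same non-zero label.*

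*Proof:* Let $F(B)$ be the basis vector $\mathbf e_{a(B)}\in\mathbb R^\tau$ if $B$ is correct, and 0 otherwise. For a cluster $\Gamma$, let $\omega_\Gamma$ be the function on oriented edges of the adjacency graph that equals the gradient $dF$ on edges with an endpoint in $\Gamma$, and vanishes elsewhere. Adjacent correct blocks have the same label, so $dF=\sum_\Gamma\omega_\Gamma$.

If a triangle of the graph has a vertex in $\Gamma$, then all its incorrect vertices are in $\Gamma$, and $\omega_\Gamma=dF$ on its three edges. So $\omega_\Gamma$ sums to zero around every triangle.

**1 - Small clusters.** The cycles of the graph are generated by the triangles and by one axis-parallel loop in each direction. Since $d\ge2$, these loops can be chosen outside $\square_\Gamma$. Hence $\omega_\Gamma=dF_\Gamma$ for a function $F_\Gamma$, which we normalize to vanish on $\Gamma$.

This function equals $\mathbf e_{a(B)}$ on $\bar\Gamma\setminus\Gamma$, and is constant on each component of the complement of $\Gamma$. It thus provides the map $\ell$. The complement of $\square_\Gamma$ is connected, so $F_\Gamma$ equals a constant $c_\Gamma$ there.

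**2 - Large clusters.** The gradient of
$$F':=F-\sum_{\Gamma\text{ small}}(F_\Gamma-c_\Gamma)$$
is the sum of the $\omega_\Gamma$ over large clusters. If $\Gamma$ is small, then a large cluster is connected, disjoint from $\Gamma$, and not contained in $\square_\Gamma$, so $F_\Gamma=c_\Gamma$ on it. Hence $F'$ vanishes on all large clusters, and provides the map $\ell$ for their union.

If there is no large cluster, then $F'$ is constant. Outside the cubes $\square_\Gamma$, all blocks are correct and $F=F'$. $\square$

### 3.2. Bound on the contour weights

The next lemma removes a contour from any state that nearly agrees with its labels. It is the only place where (1.5) is used.

**Lemma 3.5** (removal of a contour). *There is $\delta_0>0$, depending only on $d,q,p,\tau,r_0,J,\kappa$, such that the following holds for $\delta\le\delta_0$. Let $\gamma$ be a contour of size $n$, and let $\sigma$ be a state with*
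$$\sum_{B\in\bar\Gamma}\sigma(\chi_B^{a(B)})\le\delta^2n.\tag{3.6}$$
*Then there is a state $\sigma''$ such that*
$$\sigma''(\tilde H)\le\sigma(\tilde H)-\delta L^{d-1}n,\qquad S(\sigma'')\ge S(\sigma)-(3L)^dn\log q.\tag{3.7}$$

*Proof:* We cut $\sigma$ around the contour, move the outer pieces into the phase $g_1$, and compare the energies.

**1 - The new states.** Let $t\in[L/4,L/2]$ be an integer, to be chosen below. Let $\Gamma_t$ be the set of sites at distance at most $t$ from $\Gamma$, so that $|\Gamma_t|\le(3L)^dn$. Let $W_i$ be the set of sites outside $\Gamma_t$ whose block has $\ell=i$.

For $i\ne j$, a path from $W_i$ to $W_j$ with steps of $\ell^\infty$ length 1 must visit $\Gamma$. So these sets are at distance greater than $2t$, and their translates $W_i+\xi_i$ are disjoint. Define
$$\sigma':=\sigma_{\Gamma_t}\otimes\bigotimes_i|g_i\rangle\langle g_i|_{W_i},\qquad\sigma^i:=\sigma_{W_i}\otimes|g_i\rangle\langle g_i|_{\Lambda\setminus W_i}.$$
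The state $\bar\sigma^i:=T_i\sigma^iT_i^{-1}$ equals $g_1$ outside $W_i+\xi_i$. Let $\sigma''$ be the product of the marginals $\bar\sigma^i_{W_i+\xi_i}$ and of $g_1$ on the remaining sites. By subadditivity,
$$S(\sigma'')=\sum_iS(\sigma_{W_i})\ge S(\sigma)-|\Gamma_t|\log q,$$
which is the entropy bound.

For an operator $h$, set
$$\Delta(h):=\sigma(h)-\sigma'(h)-\sum_i\big(\sigma^i(h)-\langle h\rangle_i\big),$$
$$\Delta'(h):=\sigma''(h)-\langle h\rangle_1-\sum_i\big(\bar\sigma^i(h)-\langle h\rangle_1\big).$$
By symmetry $\bar\sigma^i(\tilde H)=\sigma^i(\tilde H)$, and therefore
$$\sigma(\tilde H)-\sigma''(\tilde H)=\sigma'(\tilde H)-E+\Delta(\tilde H)-\Delta'(\tilde H).\tag{3.8}$$

**2 - The energy of the contour.** We bound $\sigma'(\tilde H)-E$ from below.

**2-1 -** Let $B\in\Gamma$. Among $B$ and its adjacent blocks there is either a block labeled 0, or a pair of blocks with a common face and different non-zero labels. These blocks are incorrect, so they belong to $\Gamma$. They form a box $R=R(B)$ with sides between $L$ and $4L$. We claim that, if $\chi_{B'}^{a(B')}(\eta)<1$ for every block $B'$ of $R$, then
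$$D_R(\eta)\ge c\,\delta^{1-1/d}L^{d-1}.\tag{3.9}$$

If $D_R\ge\delta^2L^d/2$, this follows from $L\ge\delta^{-2}$. Otherwise, choose $i$ for which $Y=\{x\in R:P_x^i=1\}$ is largest. Then $|Y|\ge|R|/(2\tau)\ge\delta L^d/2$.

Some block $B'$ of $R$ has $a(B')\ne i$. By (3.4), and since $u^i_{B'}+u^j_{B'}\ge1$ for $j\ne i$, we have $u_{B'}^i>\delta$. The term $\delta^{-1}D_x$ contributes less than $\delta/2$ to this average, so $|R\setminus Y|\ge\delta L^d/2$ as well.

By the edge-isoperimetric inequality in a box of bounded aspect ratio, at least $c(\delta L^d)^{1-1/d}$ nearest-neighbor edges join $Y$ to $R\setminus Y$. Each of them ends at a defect, which proves (3.9).

**2-2 -** A block belongs to at most $3^d$ of the boxes $R(B)$. Since $t\ge p$, the states $\sigma$ and $\sigma'$ agree on $D_\Gamma$. Hence (3.9), Markov's inequality and (3.6) give
$$\sigma'(D)\ge\sigma(D_\Gamma)\ge3^{-d}c\,\delta^{1-1/d}L^{d-1}(n-3^d\delta^2n)\ge c'\delta^{1-1/d}L^{d-1}n.$$

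**2-3 -** We now account for $V$. Let $\tilde v_x=U^*v_xU$. For $x\in W_i$, the state $\sigma'$ equals $g_i$ on the ball of radius $\operatorname{dist}(x,\Gamma_t)-1$ around $x$. By Lemma 3.1,
$$|\sigma'(\tilde v_x)-\langle\tilde v_x\rangle_i|\le C\frac\delta L\operatorname{dist}(x,\Gamma_t)^{-d-2}.$$
Moreover $\langle\tilde v_x\rangle_i=\langle\tilde v_{x+\xi_i}\rangle_1$, and the sets $W_i+\xi_i$ are disjoint and miss exactly $|\Gamma_t|$ sites. Thus
$$|\sigma'(U^*VU)-\langle U^*VU\rangle_1|\le C\frac\delta L|\Gamma_t|\le C\delta L^{d-1}n.$$
Combining this with (1.5), and using $\delta L^{d-1}\ge1$ to absorb $J$, we obtain
$$\sigma'(\tilde H)-E\ge(c\,\delta^{1-1/d}-C\delta)L^{d-1}n.\tag{3.10}$$

**3 - The cost of the cut.** We estimate $\Delta$ and $\Delta'$ on each term of (3.3).

**3-1 -** The quantity $\Delta(h_{x,r})$ vanishes if $\Lambda_r(x)$ is contained in $\Gamma_t$ or in one $W_i$. It can therefore be non-zero only if
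$$|\operatorname{dist}(x,\Gamma)-t|\le r.\tag{3.11}$$
The quantity $\Delta'(h_{x,r})$ vanishes unless $\Lambda_r(x)$ meets two of the sets $W_i+\xi_i$. In that case $r>t-p>L/20$ and $\operatorname{dist}(x,\Gamma)\le r+p$.

For each $r>L/20$, at most $Cnr^d$ sites $x$ contribute to $\Delta$ or $\Delta'$. By (3.3), all these terms together contribute at most $Cn$.

**3-2 -** Let $r\le L/20$ and assume (3.11). All the sites of $Y:=\Lambda_{r+1}(x)$ are at a distance between 1 and $L$ from $\Gamma$. So they lie in blocks of $\bar\Gamma\setminus\Gamma$, and these blocks have a common label $i$.

Write $h=h_{x,r}$. Let $h'$ and $h''$ be its partial expectations in $g_i$ over $W_i$ and over $\Gamma_t$, respectively. Then
$$\Delta(h)=\sigma(k),\qquad k:=h-h'-h''+\langle h\rangle_i.$$
The operator $k$ is supported in $\Lambda_r(x)$, and satisfies $\|k\|\le4\|h\|$ and $\langle k\rangle_i=0$.

Let $y=x+(r+1,0,\dots,0)$, $P=P_y^i$ and $\Pi=\prod_{z\in Y}P_z^i$. The supports of $P$ and $k$ are disjoint, and $\Pi k\Pi=0$. Therefore
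$$k=(1-P)k(1-P)+\Pi k(P-\Pi)+(P-\Pi)kP.$$
If $P=1$ and $Y$ contains no defect, then $\Pi=1$. So $P-\Pi$ is a projection bounded by $D_Y$, and the Cauchy–Schwarz inequality gives
$$|\sigma(k)|\le\|k\|\Big(\sigma(1-P)+2\sqrt{\sigma(D_Y)}\Big)\le\|k\|\Big(\delta+\sum_{z\in Y}\sigma(u_z^i)\Big).\tag{3.12}$$
In the last step we used $2\sqrt s\le\delta+s/\delta$.

**3-3 -** By (3.4), $u_B^i\le4\delta+(1+\delta^{-1})\chi_B^i$. Hence (3.6) implies
$$\sum_{B\in\bar\Gamma\setminus\Gamma}\ \sum_{z\in B}\sigma(u_z^{a(B)})\le C\delta L^dn.$$
There are at least $L/5$ choices of $t$, and for given $x$ and $r$ at most $2r+1$ of them satisfy (3.11). Each site $z$ belongs to $(2r+3)^d$ of the balls $Y$. So the sum of (3.12) over $x$ and $r$, averaged over $t$, is at most
$$\frac CL\sum_{r\ge0}(1+r)^{-d-3}(2r+1)(2r+3)^d\,\delta L^dn\le C\delta L^{d-1}n.$$
We choose $t$ for which this sum does not exceed its average.

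**4 - Conclusion.** By (3.8), (3.10) and point 3,
$$\sigma(\tilde H)-\sigma''(\tilde H)\ge(c\,\delta^{1-1/d}-C\delta)L^{d-1}n.$$
The factor in parentheses is at least $\delta$ when $\delta$ is small enough. $\square$

We now produce a state satisfying (3.6) from the Gibbs state. For $K\ge1$ and a contour $\gamma$, set
$$\lambda:=K/\delta^2,\qquad X_\gamma:=\sum_{B\in\bar\Gamma}\hat\chi_B^{a(B)},\qquad\zeta(\gamma):=\rho(e^{-2\lambda X_\gamma}).$$

**Lemma 3.6** (bound on the weight). *Let $\delta\le\delta_0$ and $K\ge1$. If $L$ is large enough depending on $\delta$ and $K$, and*
$$\beta\ge K+(3L)^d\log q,\tag{3.13}$$
*then every contour $\gamma$ of size $n$ satisfies*
$$\zeta(\gamma)\le e^{-Kn},\qquad\mathbb P(\gamma\text{ is a contour of }a)\le2^{3^dn}e^{-Kn}.\tag{3.14}$$

*Proof:* Suppose that $\zeta:=\zeta(\gamma)>e^{-Kn}$. Let $A=e^{-\lambda X_\gamma}$, and consider the two states
$$\rho_1:=\zeta^{-1}A\rho A,\qquad\rho_2:=\zeta^{-1}\rho^{1/2}A^2\rho^{1/2}.$$
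They have the same spectrum, hence the same entropy. Below, $\mathcal F$ is the free energy of $H+V$.

**1 - The conditioned state agrees with the contour.** Since $\rho_1(e^{2\lambda X_\gamma})=1/\zeta$, Jensen's inequality gives
$$\rho_1(X_\gamma)\le\frac{Kn}{2\lambda}=\frac{\delta^2n}2.$$
By (3.5), the state $\sigma:=U^*\rho_1U$ satisfies (3.6) if $L$ is large.

**2 - The cost of conditioning.** Since $0<A\le1$, we have $\rho_2\le\rho/\zeta$. The logarithm is operator monotone, so (1.1) gives
$$\mathcal F(\rho_2)-\mathcal F(\rho)\le Kn/\beta.$$
Since $\rho$ commutes with $H+V$,
$$\rho_2(H+V)=\rho_1\big(A^{-1}(H+V)A\big).$$

The support of a term $h=h_x+v_x$ meets at most $2^d$ blocks. Let $Z$ be the part of $\lambda X_\gamma$ that comes from these blocks, so that $0\le Z\le2^d\lambda$. The rest of $\lambda X_\gamma$ commutes with $h$ and $Z$. Hence
$$\|A^{-1}hA-h\|=\Big\|\int_0^1e^{sZ}[Z,h]e^{-sZ}\,ds\Big\|\le e^{2^d\lambda}\|[Z,h]\|.$$
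We sum over $x$, using (1.3) and (3.5). With $C_*:=C_\delta\lambda e^{2^d\lambda}$, which does not depend on $L$, we find
$$\mathcal F(\rho_1)-\mathcal F(\rho)\le(C_*+K/\beta)n.$$

**3 - Comparison.** Let $\sigma''$ be the state given by Lemma 3.5. By (1.1), (3.7) and (3.13),
$$0\le\mathcal F(U\sigma''U^*)-\mathcal F(\rho)\le(C_*+1-\delta L^{d-1})n.$$
Since $d\ge2$, this is false for large $L$. This proves the first bound.

**4 - Probability of the labels.** By (3.4), $\varphi_B^a\le e^{-2\lambda\chi_B^a}$. For positive operators, Duhamel's formula gives $\|e^{-Z}-e^{-Z'}\|\le\|Z-Z'\|$. So, by (3.5), for large $L$,
$$\hat\varphi_B^a\le e^{-2\lambda\hat\chi_B^a}+(1+2\lambda)C_\delta/L\le2e^{-2\lambda\hat\chi_B^a}.$$
Taking the tensor product over the at most $3^dn$ blocks of $\bar\Gamma$ gives the second bound. $\square$

### 3.3. Long-range order

We first state the outcome of the contour estimate in the basis defined by $U$. Let
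$$\tilde\rho:=U^*\rho U,\qquad m^i:=\frac1{|\Lambda|}\sum_xP_x^i.$$

**Theorem 3.7** (one phase fills the torus). *For every $\theta>0$ there are $\beta_0,N_0<\infty$ and $v_0>0$ such that, under the hypotheses of Theorem 1.2,*
$$\tilde\rho\big(1-\max_im^i\big)\le\theta^2.$$

*Proof:* Let $z=(2\tau+2)^{3^d}e^{-K}$. Summing (3.14) over the labels, a given set of $n$ blocks supports a contour with probability at most $z^n$. At most $3^{2dn}$ connected sets of $n$ blocks contain a given block. Set
$$\epsilon_K:=\sum_{n\ge1}(4n)^d(3^{2d}z)^n,$$
which tends to 0 as $K\to\infty$.

If a block $B$ lies in $\square_\Gamma$ for a small cluster $\Gamma$ of size $n$, then $\Gamma$ contains a block at distance less than $n$ from $B$. The probability that this happens for some small cluster is at most $\epsilon_K$.

A large cluster has size $n>M/4$, so $M^d\le(4n)^d$. Summing over non-empty families of large clusters, the probability that there is one is at most $e^{\epsilon_K}-1$.

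By Lemma 3.4, any two blocks $B\ne B'$ therefore have the same non-zero label with probability at least $1-\epsilon'_K$, where $\epsilon'_K=2\epsilon_K+e^{\epsilon_K}-1$. By (3.5),
$$\sum_{i=1}^\tau\tilde\rho(\varphi_B^i\varphi_{B'}^i)\ge1-\epsilon'_K-C_\delta/L.$$
The average of $P_x^i$ over $B$ is at least $(1-3\delta)\varphi_B^i$. Also $\max_im^i\ge\sum_i(m^i)^2$, because $\sum_im^i\le1$. Averaging over pairs of blocks, weighted by their volumes, we get
$$\tilde\rho\big(\max_im^i\big)\ge(1-3\delta)^2\big(1-\epsilon'_K-C_\delta/L\big)\big(1-(2L/N)^d\big).$$
We choose $\delta$ small and $K$ large, then $L$ large, then $N_0$ large. Finally we set $v_0=\delta/L$ and take $\beta_0$ from (3.13). $\square$

**Proof of Theorem 1.2:**

**1 -** Take $\theta<\frac12$, and let $\Pi_i$ be the projection onto $\{m^i>1-\theta\}$. These projections are mutually orthogonal. By Theorem 3.7, $\Pi_0:=1-\sum_i\Pi_i$ satisfies $\tilde\rho(\Pi_0)\le\theta$. Since $T_i\Pi_iT_i^{-1}=\Pi_1$, the numbers $\tilde\rho(\Pi_i)$, $i\ge1$, are equal, and so lie in $[(1-\theta)/\tau,1/\tau]$.

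**2 -** Let $\tilde O=U^*OU$ and $o_i=\langle\tilde O\rangle_i=\langle\Omega_i|O|\Omega_i\rangle$. We show that $\|(\tilde O-o_i)\Pi_i\|$ is small. Fix a radius $s$, and let $k_x$ be $\mathbb E_{\Lambda_s(x)}(U^*O_xU)$ minus its expectation in $g_i$. Then $\|k_x\|\le2$ and, by Lemma 3.1,
$$\Big\|\tilde O-o_i-\frac1{|\Lambda|}\sum_xk_x\Big\|\le Cs^{-d-2}.$$

Let $\pi_x$ be the indicator that $\eta=g_i$ on $\Lambda_s(x)$, and let $\psi$ be a unit vector in the range of $\Pi_i$. The average over $x$ of $\|(1-\pi_x)\psi\|^2$ is at most $(2s+1)^d\theta$. If $|x-y|>2s$, then $\pi_x\pi_yk_xk_y\pi_x\pi_y=0$, so
$$|\langle\psi,k_xk_y\psi\rangle|\le8\|(1-\pi_x)\psi\|+8\|(1-\pi_y)\psi\|.$$
It follows that
$$\Big\|\frac1{|\Lambda|}\sum_xk_x\psi\Big\|^2\le16\sqrt{(2s+1)^d\theta}+4\frac{(4s+1)^d}{N^d}.$$
Taking $s$ large, then $\theta$ small and $N$ large, we obtain $\|(\tilde O-o_i)\Pi_i\|\le\epsilon/(2\tau)$.

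**3 -** We may assume that $f(0)=0$, so that $|f|\le1$ on $[-1,1]$. By the spectral theorem, $\|(f(\tilde O)-f(o_i))\Pi_i\|\le\epsilon/(2\tau)$. By the Cauchy–Schwarz inequality, $|\tilde\rho(f(\tilde O)\Pi_0)|\le\sqrt\theta$. The left side of (1.6) is thus at most $\epsilon/2+\theta+\sqrt\theta$, which is less than $\epsilon$ for small $\theta$. $\square$

**Proof of Theorem 1.4:** The Peierls condition was proved in point 3 of section 2, so only the statement on KMS states remains.

**1 -** By Lemma 3.1, there is a radius $s$, independent of $N$, such that $A_x:=\mathbb E_{\Lambda_s(x)}(UP_x^1U^*)$ is within $\frac14$ of $UP_x^1U^*$ in norm. Enlarge $r_0$ so that $r_0\ge s$, and set
$$O_x:=\tfrac12(A_x-T_2^{-1}A_xT_2).$$
The vector $T_2\Omega_1$ is a multiple of some $\Omega_j$ with $j\ne1$. Hence $\langle\Omega_1|O|\Omega_1\rangle\ge\frac14$. By (1.6) with $V=0$, $f=|\cdot|$ and $\epsilon=1/(8\tau)$,
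$$\rho(|O|)\ge\frac1{8\tau}\qquad\text{for }\beta\ge\beta_0\text{ and }N\ge N_0.\tag{3.15}$$

**2 -** Suppose that every KMS state at some $\beta\ge\beta_0$ is $G$-invariant. We use the following standard facts [BR97]. Along a subsequence, the Gibbs states converge locally to a KMS state $\omega$. This state is a mixture of extremal KMS states, and in each of those the truncated correlations vanish at infinite separation.

An operator of the form $A-T_2^{-1}AT_2$ has zero expectation in every KMS state. By dominated convergence, the expectation in $\omega$ of a product of two such operators, supported in $\Lambda_s(x)$ and $\Lambda_s(y)$, tends to 0 as $|x-y|\to\infty$. This is uniform over operators of norm at most 1, because $\omega$ is translation invariant and the local algebras are finite-dimensional.

Now $O$ is the mean, over all cubes of a fixed side $b$, of the average of $O_x$ in the cube. By operator convexity of the square, $\rho(O^2)$ is at most the mean of the second moments of these averages. Letting $N\to\infty$ along the subsequence, and then $b\to\infty$, we find that $\rho(O^2)\to0$. This contradicts (3.15). $\square$

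## References

[Ar75] H. Araki, *On uniqueness of KMS states of one-dimensional quantum lattice systems*, Commun. Math. Phys. 44 (1975).

[BG09] J.E. Björnberg, G.R. Grimmett, *The phase transition of the quantum Ising model is sharp*, J. Stat. Phys. 136 (2009).

[BHM10] S. Bravyi, M.B. Hastings, S. Michalakis, *Topological quantum order: stability under local perturbations*, J. Math. Phys. 51 (2010).

[BIV00] T. Bodineau, D. Ioffe, Y. Velenik, *Rigorous probabilistic analysis of equilibrium crystal shapes*, J. Math. Phys. 41 (2000).

[BK90] C. Borgs, R. Kotecký, *A rigorous theory of finite-size scaling at first-order phase transitions*, J. Stat. Phys. 61 (1990).

[BKU96] C. Borgs, R. Kotecký, D. Ueltschi, *Low temperature phase diagrams for quantum perturbations of classical spin systems*, Commun. Math. Phys. 181 (1996).

[BMNS12] S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, *Automorphic equivalence within gapped phases of quantum lattice systems*, Commun. Math. Phys. 309 (2012).

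[BR97] O. Bratteli, D.W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, second edition, Springer, 1997.

[CGW10] X. Chen, Z.-C. Gu, X.-G. Wen, *Local unitary transformation, long-range quantum entanglement, wave function renormalization, and topological order*, Phys. Rev. B 82 (2010).

[DFF96] N. Datta, R. Fernández, J. Fröhlich, *Low-temperature phase diagrams of quantum lattice systems. I*, J. Stat. Phys. 84 (1996).

[FL78] J. Fröhlich, E.H. Lieb, *Phase transitions in anisotropic lattice spin systems*, Commun. Math. Phys. 60 (1978).

[Gi69] J. Ginibre, *Existence of phase transitions for quantum lattice systems*, Commun. Math. Phys. 14 (1969).

[HW05] M.B. Hastings, X.-G. Wen, *Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance*, Phys. Rev. B 72 (2005).

[Ke85] T. Kennedy, *Long range order in the anisotropic quantum ferromagnetic Heisenberg model*, Commun. Math. Phys. 100 (1985).

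[LMP99] J.L. Lebowitz, A. Mazel, E. Presutti, *Liquid-vapor phase transitions for systems with finite-range interactions*, J. Stat. Phys. 94 (1999).

[NSY22] B. Nachtergaele, R. Sims, A. Young, *Quasi-locality bounds for quantum lattice systems. Part II*, Ann. Henri Poincaré 23 (2022).

[Pe36] R. Peierls, *On Ising's model of ferromagnetism*, Proc. Cambridge Philos. Soc. 32 (1936).

[PS75] S.A. Pirogov, Ya.G. Sinai, *Phase diagrams of classical lattice systems*, Theor. Math. Phys. 25 (1975).

[Ro69] D.W. Robinson, *A proof of the existence of phase transitions in the anisotropic Heisenberg model*, Commun. Math. Phys. 14 (1969).

[Ro71] R.M. Robinson, *Undecidability and nonperiodicity for tilings of the plane*, Invent. Math. 12 (1971).

[Sa11] S. Sachdev, *Quantum Phase Transitions*, second edition, Cambridge University Press, 2011.

[Si83] B. Simon, *Semiclassical analysis of low lying eigenvalues. I*, Ann. Inst. H. Poincaré A 38 (1983).

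[Sp85] E.R. Speer, *Failure of reflection positivity in the quantum Heisenberg ferromagnet*, Lett. Math. Phys. 10 (1985).

[Ya06] D.A. Yarotsky, *Ground states in relatively bounded quantum perturbations of classical lattice systems*, Commun. Math. Phys. 261 (2006).

[YL25] C. Yin, A. Lucas, *Robust symmetry breaking in gapless quantum magnets*, arXiv preprint (2025).
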